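# Tied-down counting of closed geodesics in infinite Bowen–Margulis measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the closed geodesics through a compact set in a quotient of a CAT(−1) space, assuming neither geometric finiteness nor finiteness of the Bowen–Margulis measure. If the length spectrum is non-arithmetic, their number up to length $T$ is asymptotic to $\gamma e^{\delta T}/\delta T$ in the strong Cesàro sense if and only if the Poincaré series is regularly varying with index $-\gamma$ at the critical exponent $\delta$. We also prove a Mertens theorem with no regularity assumption, and orbit counting theorems for divergent groups.

## §0 Introduction

Let $X$ be a proper CAT(−1) space, let $\Gamma$ be a discrete, torsion-free, non-elementary group of isometries of $X$, and let $M=\Gamma\backslash X$. For example, $M$ may be any non-elementary complete manifold of curvature at most $-1$. Fix $o\in X$, write $|g|=d(o,go)$, and put
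$$P(s)=\sum_{g\in\Gamma}e^{-s|g|},\qquad N(T)=\#\{g:|g|\le T\},\qquad A(T)=\sum_{|g|\le T}e^{-\delta|g|}.$$
Here $\delta>0$ is the abscissa of convergence of $P$, assumed finite. The group is *divergent* if $P(\delta)=\infty$.

A *closed geodesic* $p$ is oriented and primitive, so it is a conjugacy class of primitive hyperbolic elements. Its length is $\ell(p)$. We call $\Gamma$ *non-arithmetic* if these lengths generate a dense subgroup of $\mathbb R$.

There may be infinitely many closed geodesics of bounded length. We therefore fix a compact $K\subset M$ whose interior meets a closed geodesic. Let $\mathcal P_K$ be the set of closed geodesics meeting $K$, and let
$$\pi_K(T)=\#\{p\in\mathcal P_K:\ell(p)\le T\},\qquad \Pi(T)=\delta Te^{-\delta T}\pi_K(T).$$

### Prime geodesic theorems

Suppose that $\Gamma$ is non-arithmetic and its Bowen–Margulis measure is finite. Then $N(T)\sim Ce^{\delta T}$ [Ro], and $\Pi(T)\to1$. The latter is due to Margulis [Ma] for compact manifolds, to Roblin [Ro] for geometrically finite groups, and to Schapira and Tapie [ST] in general.

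When the measure is infinite, Roblin's theorem gives only $N(T)=o(e^{\delta T})$, and [ST] describes the count of closed geodesics as "widely unexplored". Precise results concern groups which come with a symbolic coding, such as abelian covers [PS] and Schottky products [Vi, PTV]. The closest to ours are those of Vidotto [Vi]. He treats geometrically finite Schottky groups with regularly varying cusps, and the constant $\gamma$ below already appears in his work.

### Tied-down counting

Our method comes from Aaronson and Sera [AS, §2], who build on Garsia and Lamperti [GL]. They sort the orbits returning at time $T$ by their number $k$ of excursions. If the return sequence $a$ is $\gamma$-regularly varying, the orbits with $k\asymp a(T)$ contribute $\gamma a(T)/T$, and $k/a(T)$ has a size-biased Mittag-Leffler law. Summation over $k$ removes any periodicity of the local limit theorem. This gives a lower bound, and a known Cesàro mean turns the bound into convergence.

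A closed geodesic with $k$ excursions produces $k$ returning orbits, so each must have weight $1/k$. This weight cancels both the size bias and the factor $a(T)$, leaving $\gamma/T$. To apply the idea we need a notion of excursion for an arbitrary group, and a way to compute the Cesàro mean. These are provided by Theorems D and B.

### Markov boxes

Let $\Lambda$ be the limit set, $\mathcal O=\Gamma o\cup\Lambda$, and $\iota(g)=(go,g^{-1}o)\in\mathcal O^2$. The function $\rho(x,y)=e^{-(x|y)_o}\le1$ is continuous on $(X\cup\partial X)^2$ and satisfies the triangle inequality [NS]. Redefined as $0$ on the diagonal, it metrizes the compact space $\mathcal O$.

The cocycle $b(g,x)=d(o,gx)-d(o,x)$ extends continuously to $\partial X$, and direct computation gives
$$b(g,x)=|g|+2\log\rho(g^{-1}o,x),\qquad \rho(gx,gy)=\frac{e^{-|g|}\rho(x,y)}{\rho(g^{-1}o,x)\,\rho(g^{-1}o,y)}.\tag{0.1}$$
A hyperbolic $g$ has attracting and repelling fixed points $g^\pm$, and $\ell(g)=b(g,g^+)$.

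Given distinct $\xi^\pm\in\Lambda$, put $\kappa=\rho(\xi^+,\xi^-)$ and
$$\Omega^\pm=\{o\}\cup\{x\in\mathcal O:\rho(x,\xi^\pm)\le\kappa/4\}.$$
Call $g$ *forward* if $e^{-|g|}\le\kappa^3/128$ and $\iota(g)\in\Omega^+\times\Omega^-$. In that case $\rho(g^{-1}o,\cdot)\ge\kappa/2$ on $\Omega^+$, so for $x,y\in\Omega^+$
$$\begin{gathered}\rho(gx,gy)\le4\kappa^{-2}e^{-|g|}\rho(x,y)\le\tfrac16\rho(x,y),\\ \max(1,|g|-C)\le b(g,x)\le|g|,\qquad |b(g,x)-b(g,y)|\le C\rho(x,y).\end{gathered}\tag{0.2}$$
The same holds for $g^{-1}$ on $\Omega^-$.

Let $U,V$ be open in $\Lambda$, with $\xi^+\in U\subset\Omega^+$ and $\xi^-\in V\subset\Omega^-$. Consider the monoid
$$\Sigma=\{g\in\Gamma:\ gU\subset U,\ g^{-1}V\subset V\}.$$
We call $U\times V$ a *Markov box* if

- **(M1)** every $g\in\Sigma\setminus\{e\}$ is forward, and
- **(M2)** whenever $g(U\times V)$ meets $U\times V$, either $g$ or $g^{-1}$ lies in $\Sigma$.

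A geodesic of $M$ *crosses* the box if some lift runs from a point of $V$ to a point of $U$.

Throughout, $C<\infty$ and $\vartheta<1$ denote positive constants which may change from line to line, and $\mathsf D_x$ is the unit mass at $x$. For Karamata's theorems and Potter's bounds see [BGT].

## §1 Results & examples

### Closed geodesics

**Theorem A.** *Let $\Gamma$ be non-arithmetic and let $0\le\gamma\le1$. The following are equivalent:*

1. *$A(T)$, or equivalently $P(\delta+1/T)$, is regularly varying with index $\gamma$;*
2. *$\frac1R\int_0^R\Pi(T)\,dT\to\gamma$ as $R\to\infty$;*
3. *$\frac1R\int_0^R|\Pi(T)-\gamma|\,dT\to0$ as $R\to\infty$.*

*When they hold, $\liminf_{T\to\infty}\Pi(T)=\gamma$.*

Thus, for $\gamma>0$,
$$\pi_K(T)\sim\gamma\,\frac{e^{\delta T}}{\delta T}\qquad\text{as }T\to\infty\text{ outside a set of density zero.}\tag{PGT}$$
Neither $K$ nor the slowly varying part of $A$ affects the right side. The second example below shows that the exceptional set cannot be dropped for any $\gamma\in(0,1)$. We do not characterize the groups for which it can.

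The next result needs neither regular variation nor non-arithmeticity.

**Theorem B.** *For every $\Gamma$ and $K$ as in §0,*
$$\sum_{p\in\mathcal P_K,\ \ell(p)\le T}e^{-\delta\ell(p)}=\log A(T)+O(1).$$
*Moreover, $\sum_{p\in\mathcal P_K}e^{-s\ell(p)}-\log P(s)$ has a finite limit as $s\downarrow\delta$.*

In other words, the zeta function $\prod_{\mathcal P_K}(1-e^{-s\ell(p)})^{-1}$ is always asymptotic to a constant multiple of the Poincaré series.

### Orbits

For divergent $\Gamma$, let $\mu$ be the Patterson–Sullivan probability at $o$. For $F\in C(\mathcal O^2)$ put $N_F(T)=\sum_{|g|\le T}F(\iota(g))$.

**Theorem C.** *Let $\Gamma$ be divergent and non-arithmetic.*

1. *For every $F\in C(\mathcal O^2)$ and $r\in\mathbb R$,*
$$\int_0^Re^{-\delta T}\Big|N_F(T+r)-e^{\delta r}N(T)\!\int\! F\,d(\mu\otimes\mu)\Big|\,dT=o\Big(\int_0^Re^{-\delta T}N(T)\,dT\Big).$$
2. *If $A$ is regularly varying with index $\gamma\in(0,1]$ and $u(T)=\gamma A(T)/T$, then*
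$$\liminf_{T\to\infty}\frac{\delta e^{-\delta T}N(T)}{u(T)}=1,\qquad\int_1^R|\delta e^{-\delta T}N(T)-u(T)|\,dT=o(A(R)).$$
3. *If moreover $\gamma>\frac12$, then $N(T)\sim u(T)e^{\delta T}/\delta$, with no exceptional set.*

### Existence of Markov boxes

**Theorem D.** *For every $\Gamma$ and $K$ as in §0 there is a Markov box such that all geodesics crossing it meet $K$.*

A Markov box yields a full shift on countably many letters. Earlier codings use compactness [CLT], geometric finiteness [LP], or a Schottky structure [Vi].

We assume Theorem D until its proof in §5. Theorems B, A and C are proved in §§2, 3 and 4.

### Example: abelian covers

For a $\mathbb Z^d$-cover of a closed hyperbolic surface, $N(T)\sim Ce^TT^{-d/2}$ [PS]. If $d=1$, (PGT) holds with $\gamma=\frac12$. If $d=2$, the first sum in Theorem B is $\log\log T+O(1)$.

### Example: exceptional sets

Fix $\gamma\in(0,1)$ and $q>1/(1-\gamma)$. Start from a half-line with vertices $0,1,2,\dots$ and unit edges. For each $j\ge j_0$, attach at the vertex $n_j=\lfloor\log\log j\rfloor$ a number $\lceil e^{j^q+2n_j}j^{-1-q\gamma}\rceil$ of loops of length $j^q$. Attach two further loops at $o=0$. The universal cover of this graph is a proper tree.

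The quantity $1-1/P$ is additive when graphs are joined at their base points, by the normal form in a free product. A loop of length $\ell$ contributes $2/(1+e^{s\ell})$. Let $v_n(s)$ be the total contribution of the loops at $n$. Let $y_n(s)$ be the value of $1-1/P$ for the part of the graph from $n$ onwards. Then
$$y_n=v_n+\frac{e^{-2s}y_{n+1}}{1-(1-e^{-2s})y_{n+1}}.$$
Take $j_0$ so large that $n_{j_0}\ge1$ and $\sum_{n\ge1}v_n(1)\le\frac14$. Truncating the graph and passing to the limit gives $\sum_{n\ge1}y_n(s)\le\frac12$ for $s\ge1$. Choose the two loops at $0$ with incommensurable lengths and so that $y_0(1)=1$. Then $\delta=1$ and the group is non-arithmetic.

Subtract the recursions at $s=1$ and $s=1+t$, and iterate:
$$\frac1{P(1+t)}=O(t)+\sum_nc_n(t)e^{-2n}\big(v_n(1)-v_n(1+t)\big),$$
where $c_n(t)^{-1}=\prod_{i=1}^n\big(1-(1-e^{-2})y_i(1)\big)\big(1-(1-e^{-2})y_i(1+t)\big)$. The $c_n(t)$ are bounded, and have a positive limit as $n\to\infty$ and $t\to0$. Hence
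$$1/P(1+t)\sim C\sum_jj^{-1-q\gamma}(1-e^{-tj^q})\sim C't^\gamma,$$
and Theorem A applies with $K$ a neighbourhood of $0$.

Now consider the closed geodesics made of one fixed loop at $0$, one loop of length $j^q$, and the segment joining them. They have a common length $T_j=j^q+2n_j+O(1)$. Therefore $\Pi(T_j)\ge C^{-1}j^{q-1-q\gamma}\to\infty$.

## §2 Proof of Theorem B

**Opening remark.** There is $r_K$ such that every $p\in\mathcal P_K$ has a representative $g$ with $|g|\le\ell(p)+2r_K$. If $P(\delta)<\infty$, it follows that $\sum_{\mathcal P_K}e^{-\delta\ell(p)}<\infty$, and Theorem B is immediate. So let $\Gamma$ be divergent, and fix a box as in Theorem D.

### Words

Let $\Omega$ be the closure of $\Sigma o$. By (M1) it is a $\Sigma$-invariant subset of $\Omega^+$. By (0.2),
$$|v|+|w|-C\le|vw|\le|v|+|w|\qquad(v,w\in\Sigma).\tag{2.1}$$
Every $w\in\Sigma\setminus\{e\}$ is hyperbolic, with $w^+\in\Omega\cap\overline U$ and $w^-\in\overline V$. Since $\rho(w^+,wo)\le Ce^{-|w|}$,
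$$|w|-C\le\ell(w)\le|w|,\qquad\ell(w)=|w|+2\log\rho(wo,w^{-1}o)+O(e^{-|w|}).\tag{2.2}$$
Finally, fix $\alpha,\beta\in\Gamma$ and let $g=\alpha w\beta^{-1}$. As $w\to\infty$ in $\Gamma$, the cocycle identity and continuity give
$$\operatorname{dist}\big(\iota(g),(\alpha wo,\beta w^{-1}o)\big)\to0,\qquad |g|=|w|+b(\alpha,wo)+b(\beta,w^{-1}o)+o(1).\tag{2.3}$$

**Lemma 2.1.**

1. *$\Sigma$ is a free monoid on a countable alphabet $\mathcal A$.*
2. *If $\iota(g_n)$ converges to a point of $U\times V$, then $g_n\overline U\subset U$ and $g_n^{-1}\overline V\subset V$ for large $n$.*
3. *If $\Gamma$ is non-arithmetic, the numbers $\ell(w)$, $w\in\Sigma\setminus\{e\}$, generate a dense subgroup of $\mathbb R$.*

**Proof.** (1) A product $w$ of $k$ non-trivial elements of $\Sigma$ has $|w|\ge k$, by (0.2). So $\Sigma$ is generated by the set $\mathcal A$ of its non-trivial indecomposable elements. Suppose that $v,v'\in\mathcal A$ and that $vU$ meets $v'U$. Both $vV$ and $v'V$ contain $V$, so (M2) puts $v^{-1}v'$ or its inverse in $\Sigma$. Hence $v=v'$. Thus $wU$ determines the first letter of $w$, and freeness follows by induction.

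(2) By (0.1), $\rho(g_nx,g_no)=e^{-|g_n|}/\rho(g_n^{-1}o,x)\to0$ uniformly for $x\in\overline U$. Now use that $U$ is open in $\Lambda$. The claim for $V$ is symmetric.

(3) Let $g\in\Gamma$ be hyperbolic. As $\Gamma$ acts minimally on $\Lambda$, there are $\alpha,\beta$ with $(g^+,g^-)\in\alpha U\times\beta V$. By (2), $w_n=\alpha^{-1}g^n\beta\in\Sigma$ for large $n$. By (2.2) and (2.3), $\ell(w_n)-|g^n|$ converges. Since $|g^{n+1}|-|g^n|=b(g,g^no)\to\ell(g)$, we get $\ell(w_{n+1})-\ell(w_n)\to\ell(g)$. ∎

By minimality there is a finite $E\subset\Gamma$ with $EU=EV=\Lambda$. Choose a continuous partition of unity $(\psi_{\alpha\beta})_{\alpha,\beta\in E}$ on $\mathcal O^2$ with $\Lambda^2\cap\operatorname{supp}\psi_{\alpha\beta}\subset\alpha U\times\beta V$. By Lemma 2.1(2) and compactness, all but finitely many $g\in\Gamma$ satisfy
$$\psi_{\alpha\beta}(\iota(g))>0\ \Longrightarrow\ g\in\alpha\Sigma\beta^{-1}.\tag{2.4}$$
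The same lemma provides a non-empty word $c$ with $c\overline U\subset U$ and $c^{-1}\overline V\subset V$, which we fix.

### Transfer operators

The sums $\sum_{\mathcal A^k}e^{-s|w|}$ are supermultiplicative in $k$, and summable in $k$ when $s>\delta$. So they are less than $1$ for $s>\delta$, and at most $1$ at $s=\delta$. By (2.4), they are not summable at $s=\delta$.

Following Lalley [La], we use operators acting on finite as well as infinite words. For $\operatorname{Re}z\ge0$ and $f\in\operatorname{Lip}(\Omega)$ put
$$L_zf(x)=\sum_{v\in\mathcal A}e^{-(\delta+z)b(v,x)}f(vx).$$
By (0.2), $z\mapsto L_z$ is norm continuous, and for $|z|\le1$
$$\|L_z-L_0\|\le C\epsilon(|z|),\qquad\epsilon(t):=\sum_{v\in\mathcal A}e^{-\delta|v|}\min(1,t|v|).$$

Also by (0.2), $L_0$ maps the cone $\{f>0:\operatorname{Lip}(\log f)\le D\}$ into the corresponding cone with constant $D/6+C$. For large $D$ the image has finite projective diameter, so Birkhoff's contraction theorem gives a spectral gap (see [Li]). By the first paragraph, the leading eigenvalue is $1$. Thus $L_0^k=h\otimes\nu+O(\vartheta^k)$, where $h>0$, $\nu$ is a probability and $\nu(h)=1$.

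Perturbation of a simple isolated eigenvalue gives, uniformly for small $z$,
$$L_z^k=\lambda(z)^k\,h_z\otimes\nu_z+O(\vartheta^k),\qquad\|h_z-h\|+\|\nu_z-\nu\|=O(\epsilon(|z|)),\tag{2.5}$$
with $\nu(h_z)=\nu_z(h_z)=1$. Hence
$$\lambda(z)=\nu(L_zh)+\nu\big((L_z-L_0)(h_z-h)\big)=\mathbb E e^{-z\varphi}+O(\epsilon(|z|)^2).\tag{2.6}$$
Here $\varphi$ is the variable $b(v,x)$ under the probability $e^{-\delta b(v,x)}h(vx)\,d\nu(x)$ on $\mathcal A\times\Omega$. Since $1-\mathbb Ee^{-t\varphi}\asymp\epsilon(t)$, we may define, for large $T$,
$$a(T):=\frac1{1-\lambda(1/T)}\asymp\frac1{\epsilon(1/T)}.$$
In particular $a(T)\to\infty$, $a(2T)\asymp a(T)$ and $a(T)=O(T)$.

The measures $m_k=\sum_{w\in\mathcal A^k}e^{-\delta|w|}\mathsf D_{|w|}$ have masses in $[C^{-1},1]$. For large $T$,
$$m_k[T,\infty)\le Ck/a(T),\qquad m_k[0,T]\le Ce^{-k/a(T)}.\tag{2.7}$$
For the first bound, dominate $\min(1,|w|/T)$ by the sum of the same quantity over the letters of $w$, and use (2.1). For the second, use $m_k[0,T]\le eL_{1/T}^k1(o)$ and (2.5).

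### Closed geodesics as cyclic words

Let $\mathcal W_k$ consist of the words $w\in\mathcal A^k$ which are not proper powers in $\Sigma$ and satisfy $(w^+,w^-)\in U\times V$.

**Lemma 2.2.**

1. *The words in $\bigcup_k\mathcal W_k$ represent precisely the closed geodesics crossing the box. Each such $p$ has exactly $k(p)$ representatives, all lying in $\mathcal W_{k(p)}$.*
2. *$\sum_{w\in\mathcal A^k\setminus\mathcal W_k}e^{-\delta\ell(w)}=O(\vartheta^k)$.*
3. *The sum of $e^{-\delta\ell(p)}$ over those $p\in\mathcal P_K$ which do not cross the box is finite.*

**Proof.** (1) A hyperbolic $g$ with $(g^+,g^-)\in U\times V$ lies in $\Sigma$. Indeed (M2) applies, and $g^{-1}\in\Sigma$ would force $g^-\in\overline U$. This also applies to the roots of $g$, so primitivity in $\Gamma$ and in $\Sigma$ agree.

If $w=w_1w_2\in\mathcal W_k$, the fixed points of $w_2w_1$ are $w_2w^+\in U$ and $w_1^{-1}w^-\in V$. So the $k$ distinct rotations of $w$ lie in $\mathcal W_k$.

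Conversely, suppose that $wg=gw'$ with $w,w'\in\bigcup_k\mathcal W_k$ and $g\in\Gamma$. Then $g$ carries the fixed points of $w'$ to those of $w$. By (M2) we may assume that $g\in\Sigma$, after exchanging $w$ and $w'$ if necessary. In a free monoid, this equation makes $w'$ a rotation of $w$.

(2) Fix a word $c'\in\mathcal A^j$. Deleting the term $c'$ from $L_0^j$ leaves a positive operator $L'$ with $L'h\le\vartheta h$. Therefore
$$\sum_{w\in\mathcal A^k,\ c'\text{ does not occur in }w}e^{-\delta|w|}=O(\vartheta^k),\tag{2.8}$$
with constants depending on $c'$. A word containing $c$ has its fixed points in $U\times V$. So it remains to consider proper powers $w=v^i$. For these $\ell(w)\ge\ell(v)+k/2$, and their total weight is at most $Cke^{-\delta k/2}$.

(3) Represent $p$ by $g$ as in the opening remark. By (0.1), $\rho(g^{-1}o,g^+)\ge e^{-r_K}$. With finitely many exceptions, $g=\alpha w\beta^{-1}$ with $\alpha,\beta\in E$ and $w\in\Sigma$. The point $x=\beta^{-1}g^+$ then satisfies $\rho(w^{-1}o,x)\ge\rho_0$, where $\rho_0>0$ depends only on $r_K$ and $E$.

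Suppose that $w=w_1w_2$, where $w_1$ ends with $c^j$ and $w_2$ begins with $c^j$. By (0.2), $\rho(w^{-1}o,w_2^{-1}o)\le Ce^{-j}$. So $\rho(w_2^{-1}o,x)\ge\rho_0/2$ for large $j$, and (0.1) gives $\rho(w_2x,w_2\xi^+)\le Ce^{-j}$. The point $w_2\xi^+$ lies in the compact subset $c\overline U$ of $U$. Hence, for a large $j$ independent of $p$,
$$(\alpha w_1)^{-1}g^+=w_2x\in U.$$
Symmetrically $(\alpha w_1)^{-1}g^-\in V$, so $p$ crosses the box.

Thus, if $p$ does not cross the box, $c^{2j}$ does not occur in $w$. The triple $(\alpha,w,\beta)$ determines $p$, and $\ell(p)\ge|w|-C$. The claim follows from (2.8). ∎

The next lemma is a form of Ruelle's estimate for periodic points.

**Lemma 2.3.** *Uniformly for small $t\ge0$, $\ \sum_{w\in\mathcal A^k}e^{-(\delta+t)\ell(w)}=\lambda(t)^k+O(\vartheta^k)$.*

**Proof.** Let $j=\lfloor k/2\rfloor$. If $w$ begins with $v\in\mathcal A^j$, then $\rho(w^+,vo)\le6^{-j}$, so $\ell(w)=b(w,vo)+O(6^{-j})$. With $e_v=e^{-(\delta+t)b(v,\cdot)}$, the sum is therefore
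$$(1+O(6^{-j}))\sum_{v\in\mathcal A^j}L_t^{k-j}e_v(vo).$$
Since $\sum_v\|e_v\|\le C$, (2.5) turns the last sum into $\lambda(t)^{k-j}\sum_vh_t(vo)\nu_t(e_v)+O(\vartheta^k)$. The functional $\nu_t$ is positive, and $h_t(vo)=(1+O(6^{-j}))h_t(vx)$ for $x\in\Omega$. So
$$\sum_vh_t(vo)\nu_t(e_v)=(1+O(6^{-j}))\,\nu_t(L_t^jh_t)=(1+O(6^{-j}))\,\lambda(t)^j.\qquad∎$$

### The two ends of a word

The measures $\hat\nu_j=\sum_{v\in\mathcal A^j}e^{-\delta|v|}h(vo)\mathsf D_{v^{-1}o}$ have mass $h(o)$. Since $L_0h=h$, one obtains $\hat\nu_{j+1}$ from $\hat\nu_j$ by moving mass a distance at most $6^{-j}$. So they converge weakly to a measure $\hat\nu$. Put $\eta=\nu\otimes\hat\nu$.

**Lemma 2.4.** *Let $q_n\ge0$ be weights on $\Sigma$ and let $I\ge0$. Suppose that for all $v\in\Sigma$ and $f\in\operatorname{Lip}(\Omega)$,*
$$\sum_{w\in\Sigma v}q_n(w)f(wo)\to I\,e^{-\delta|v|}h(vo)\nu(f).$$
*Then $\sum_wq_n(w)\mathsf D_{\iota(w)}\to I\eta$ weakly.*

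**Proof.** The sets $\Sigma v$, $v\in\mathcal A^j$, are disjoint. Their limiting masses add up to the limiting total mass $Ih(o)$, so finitely many of them carry almost all of it. On $\Sigma v$ we have $\rho(w^{-1}o,v^{-1}o)\le6^{-j}$. Hence, for Lipschitz $f$ and $f'$, every limit point of the integrals of $f\otimes f'$ is within $O(6^{-j})$ of $I\nu(f)\hat\nu_j(f')$. Let $j\to\infty$. ∎

Apply this first with $q_k(w)=e^{-\delta|w|}1_{\mathcal A^k}(w)$. By (2.2) and Lemma 2.3,
$$\int\rho^{-2\delta}\,d\eta=1.\tag{2.9}$$

Apply it next with $q_t(w)=(1-\lambda(t))e^{-(\delta+t)|w|}$ and $t\downarrow0$. The hypothesis holds by (2.5). Inserting the partition of unity into $P$ and using (2.3) and (2.4), we get
$$(1-\lambda(t))P(\delta+t)\to c_0:=\sum_{\alpha,\beta\in E}\int\psi_{\alpha\beta}(\alpha x,\beta y)e^{-\delta(b(\alpha,x)+b(\beta,y))}\,d\eta(x,y).\tag{2.10}$$
Here $c_0\ge h(o)>0$, because $\Sigma\subset\Gamma$.

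### Proof of Theorem B: conclusion

By Lemma 2.2, the measures
$$\sum_{p\in\mathcal P_K}e^{-\delta\ell(p)}\mathsf D_{\ell(p)}\qquad\text{and}\qquad\sum_{k\ge1}\frac1k\sum_{w\in\mathcal A^k}e^{-\delta\ell(w)}\mathsf D_{\ell(w)}$$
differ by a finite signed measure. By Lemma 2.3 and dominated convergence, the Laplace transform of the second is $-\log(1-\lambda(t))+\text{const}+o(1)$ as $t\downarrow0$. With (2.10), this proves the second assertion.

By Lemma 2.3 and (2.7), the mass which the $k$-th inner sum gives to $[0,T]$ is $1+O(\vartheta^k)+O(k/a(T))$. It is also $O(e^{-k/a(2T)})$. Use the first estimate for $k\le a(T)$ and the second for larger $k$. The total mass of $[0,T]$ is then $\log a(T)+O(1)$.

Finally, $A(T)\asymp a(T)$. Indeed $A(T)\le eP(\delta+1/T)\le Ca(T)$. In the other direction, (2.7) gives $A(T)\ge\sum_{k\le\varepsilon a(T)}m_k[0,T]\ge a(T)/C$ for a small fixed $\varepsilon$. ∎

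## §3 Proof of Theorem A

For $0<\gamma\le1$, let $Z>0$ satisfy $\mathbb Ee^{-zZ}=e^{-z^\gamma}$, and let $Y=Z^{-\gamma}$ be the associated Mittag-Leffler variable. If $A$ is regularly varying with index $\gamma$, then $\Gamma$ is divergent. The constant in Karamata's theorem equals $\mathbb EY$, so (2.10) gives
$$A(T)\sim\mathbb E(Y)\,P(\delta+1/T)\sim c_0\,\mathbb E(Y)\,a(T).\tag{3.1}$$

### A tied-down local limit theorem

This is our counterpart of [AS, Lemmas 2.1 and 2.2]. The averaging over $k$ is done by summation by parts, so no local limit theorem for a fixed $k$ is needed.

**Lemma 3.1.** *Let $\Gamma$ be non-arithmetic and $A$ regularly varying with index $\gamma\in(0,1]$. Let $0\le G\in C_c^\infty(0,\infty)$ and $F\in C_c(\Omega^+\times\Omega^-\times\mathbb R)$. As $T\to\infty$,*
$$\frac T{a(T)}\sum_kG\Big(\frac k{a(T)}\Big)\sum_{w\in\mathcal A^k}e^{-\delta|w|}F(\iota(w),|w|-T)\to\gamma\,\mathbb E[YG(Y)]\int F\,d\eta\,ds.\tag{TD}$$
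*Moreover,*
$$\sup_s\sum_kG(k/a(T))\,m_k[s,s+1]=O(a(T)/T).\tag{3.2}$$

**Proof.** Write $a=a(T)$.

*Step 1: the eigenvalue.* The function $\exp(-a(1-\mathbb Ee^{-z\varphi/T}))$ is the Laplace transform of a compound Poisson law. By (2.6) and the regular variation of $a$, it tends to $e^{-z^\gamma}$ for $z>0$. So these laws converge weakly. Their transforms, and hence the continuous logarithms of the transforms, converge locally uniformly on $\operatorname{Re}z\ge0$. By (2.6) again,
$$a\,(1-\lambda(z/T))\to z^\gamma\qquad(\operatorname{Re}z\ge0).$$
Taking $z=\pm i$ gives $|1-\lambda(i\theta)|\sim1/a(1/|\theta|)$ as $\theta\to0$. By Potter's bounds there is $\theta_0>0$ with
$$a\,|1-\lambda(iy/T)|\ge C^{-1}|y|^{\gamma/2}\qquad(1\le|y|\le\theta_0T).\tag{3.3}$$

*Step 2: non-zero frequencies.* For real $\theta$, (0.2) gives $\|L_{i\theta}^kf\|_\infty\le C\|f\|_\infty$ and
$$\operatorname{Lip}(L_{i\theta}^kf)\le C6^{-k}\operatorname{Lip}(f)+C(1+|\theta|)\|f\|_\infty.$$
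So the powers of $L_{i\theta}$ are bounded. By Hennion's theorem [He], its essential spectral radius is at most $1/6$.

We claim that $I-L_{i\theta}$ is invertible for $\theta\ne0$. Otherwise $L_{i\theta}(hf)=hf$ for some $f$ with $\max|f|=1$. Then $f(x)$ is a convex combination, with positive weights, of the numbers $e^{-i\theta b(w,x)}f(wx)$, $w\in\mathcal A^k$. So the closed set $\{|f|=1\}$ is $\Sigma$-invariant, and on it $f(wx)=e^{i\theta b(w,x)}f(x)$. This set contains every $w^+$. Hence $e^{i\theta\ell(w)}=1$ for all $w$, contradicting Lemma 2.1(3).

*Step 3: summation over $k$.* Fix $j\ge0$ and an integer $n>2/\gamma$. Put
$$S_T(\theta)=\sum_{k\ge0}G\Big(\frac{k+j}a\Big)L_{i\theta}^k.$$
The $n$-th differences of the coefficients are $O(a^{-n})$, and only $O(a)$ of them are non-zero. So $\|(I-L_{i\theta})^nS_T(\theta)\|=O(a^{1-n})$, locally uniformly in $\theta$. By Step 2, $\|S_T(\theta)\|=o(a/T)$ uniformly on compact subsets of $\mathbb R\setminus\{0\}$.

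For $\theta=y/T$ with $|\theta|\le\theta_0$, (2.5) gives
$$S_T(\theta)=a\,\Phi_T(y)\,h_{i\theta}\otimes\nu_{i\theta}+o(a/T),\qquad\Phi_T(y)=\frac1a\sum_kG\Big(\frac{k+j}a\Big)\lambda(iy/T)^k.$$
Since $|\lambda(i\theta)|\le1$, the same summation by parts and (3.3) give the integrable bound $|\Phi_T(y)|\le C\min(1,|y|^{-n\gamma/2})$. By Step 1,
$$\Phi_T(y)\to\Phi(y):=\int G(r)e^{-r(iy)^\gamma}dr.$$

Now $\Phi$ is the Fourier transform of the mixture, with weight $G(r)\,dr$, of the laws of $r^{1/\gamma}Z$. The distribution function of this mixture is $s\mapsto\mathbb E\int_0^{s^\gamma Y}G(r)\,dr$. Fourier inversion at $s=1$ gives
$$\frac1{2\pi}\int e^{iy}\Phi(y)\,dy=\gamma\,\mathbb E[YG(Y)].$$

*Step 4: inversion.* Let $\chi(s)=\int e^{-i\theta s}\check\chi(\theta)\,d\theta$ be integrable, with $\check\chi\in C_c(\mathbb R)$. For $w\in\mathcal A^k$ put
$$q_T(w)=\tfrac Ta\,G(k/a)\,e^{-\delta|w|}\chi(|w|-T).$$
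For $v\in\mathcal A^j$ and $0\le f\in\operatorname{Lip}(\Omega)$, Step 3 and dominated convergence give
$$\begin{aligned}\sum_{w\in\Sigma v}q_T(w)f(wo)&=\frac Ta\,e^{-\delta|v|}\int\check\chi(\theta)e^{i\theta(T-|v|)}S_T(\theta)f(vo)\,d\theta\\&\to\gamma\,\mathbb E[YG(Y)]\Big(\int\chi\Big)e^{-\delta|v|}h(vo)\nu(f).\end{aligned}$$
For positive measures on $\mathbb R$, convergence on these test functions implies vague convergence [Br, §10.2]. So the limit also holds for $0\le\chi\in C_c(\mathbb R)$. Lemma 2.4 now gives (TD) for product functions, and the general case follows by uniform approximation.

For (3.2), take $v=e$, $f=1$ and $\chi\ge1_{[0,1]}$ with $\check\chi\in C_c$. The supremum is then at most $\int|\check\chi(\theta)|\,\|S_T(\theta)\|\,d\theta=O(a/T)$. ∎

### The Cesàro mean: (1) ⇔ (2)

This step parallels the theory of harmonic renewal measures [GOT]. Put
$$J(t)=\int_0^\infty e^{-tT}\,\frac{\Pi(T)}T\,dT=\frac\delta{\delta+t}\sum_{p\in\mathcal P_K}e^{-(\delta+t)\ell(p)}.$$
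We have $P(\delta+t)=O(1/t)$, by (2.10) if $\Gamma$ is divergent and trivially otherwise. So Theorem B gives $J(t)=\log P(\delta+t)+\text{const}+o(1)$.

Condition (1) therefore says that $J(t)-J(rt)\to\gamma\log r$ as $t\downarrow0$, for every $r>0$. As $J'$ is monotone, this is equivalent to $-tJ'(t)\to\gamma$. But $-J'$ is the Laplace transform of $\Pi\ge0$. By Karamata's theorem, the last condition is equivalent to (2).

### The lower bound: (1) ⇒ (3)

We show that $\liminf\Pi\ge\gamma$, and may assume $\gamma>0$. Set $k(p)=0$ if $p$ does not cross the box. Take $G$ as in Lemma 3.1, and $\chi\in C_c(\mathbb R)$ with $0\le\chi(s)\le\delta e^{\delta s}1_{s\le0}$. By Lemma 2.2(1),
$$\delta Te^{-\delta T}\sum_{p\in\mathcal P_K,\ \ell(p)\le T}G\Big(\frac{k(p)}a\Big)\ge\frac Ta\sum_k\frac{G(k/a)}{k/a}\sum_{w\in\mathcal W_k}e^{-\delta\ell(w)}\chi(\ell(w)-T).$$
Only $k\ge a/C$ contribute. So by Lemma 2.2(2), replacing $\mathcal W_k$ by $\mathcal A^k$ changes the right side by $o(1)$.

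In view of (2.2), apply (TD) with the cutoff $G(r)/r$ and with
$$F(x,y,s)=\rho(x,y)^{-2\delta}\chi(s+2\log\rho(x,y)).$$
By (2.9), the right side tends to $\gamma\,\mathbb E[G(Y)]\int\chi$. Letting $\int\chi\uparrow1$, we obtain
$$\liminf_{T\to\infty}\ \delta Te^{-\delta T}\sum_{p\in\mathcal P_K,\ \ell(p)\le T}G\Big(\frac{k(p)}{a(T)}\Big)\ge\gamma\,\mathbb E[G(Y)].\tag{3.4}$$
Letting $G\uparrow1$ gives $\liminf\Pi\ge\gamma$.

Now write $|\Pi-\gamma|=(\Pi-\gamma)+2(\gamma-\Pi)^+$. The Cesàro mean of the first term tends to $0$ by (2), and the second term tends to $0$. This proves (3). Clearly (3) implies both (2) and $\liminf\Pi\le\gamma$. ∎

### Remark about occupation times

Let $\gamma>0$, and let $T\to\infty$ along any set on which $\Pi(T)\to\gamma$. Choose $p$ uniformly among the geodesics counted by $\pi_K(T)$. By (3.4) and the portmanteau theorem, $k(p)/a(T)$ converges in distribution to $Y$. So closed geodesics obey the ordinary Mittag-Leffler law, whereas the orbit segments in (TD) obey the size-biased law of [AS].

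## §4 Proof of Theorem C

### Part (1)

We use three facts from [Ro, Chapters 1 and 2].

- $N(T)=O(e^{\delta T})$. Hence $A(T+1)-A(T)=O(1)$ and $\int_0^R\delta e^{-\delta T}N(T)\,dT=A(R)+O(1)$.
- For divergent $\Gamma$, $\mu$ is the only probability on $\partial X$ with $\int f(gx)e^{-\delta b(g,x)}d\mu=\int f\,d\mu$ for all $g\in\Gamma$ and all continuous $f$.
- If $\Gamma$ is also non-arithmetic, the action $g(x,s)=(gx,s+b(g,x))$ is ergodic for $\mu\otimes\mathrm{Leb}$.

The argument is a weak limit argument in the manner of Babillot [Ba]. For measurable $\sigma:[0,\infty)\to[-1,1]$ define
$$\mathcal M_T=\sum_{g\in\Gamma}e^{-\delta|g|}\mathsf D_{(\iota(g),|g|-T)},\qquad\mathcal M_R^\sigma=\frac1{A(R)}\int_0^R\sigma(T)\mathcal M_T\,dT.$$
If $\chi\ge0$ is a function of $s$ which vanishes on $(r,\infty)$, then
$$\int_0^R\mathcal M_T(\chi)\,dT\le A(R+r)\|\chi\|_1.\tag{4.1}$$
So the $\mathcal M_R^\sigma$ are locally bounded.

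Let $\mathcal M$ be a vague limit point as $R\to\infty$. Since $A(R)\to\infty$, it is carried by $\Lambda^2\times\mathbb R$. Substitute $\alpha g\beta^{-1}$ for $g$ and use (2.3). With $b=b(\alpha,x)+b(\beta,y)$, this gives
$$\int e^{-\delta b}H(\alpha x,\beta y,s+b)\,d\mathcal M=\int H\,d\mathcal M\qquad(H\in C_c,\ \alpha,\beta\in\Gamma).\tag{4.2}$$

Suppose first that $\sigma\equiv1$. Since $A$ has bounded increments, $\mathcal M$ is the product of a probability on $\Lambda^2$ with Lebesgue measure. By (4.2) and the uniqueness of $\mu$, applied in each variable, $\mathcal M=\mu\otimes\mu\otimes\mathrm{Leb}$.

For general $\sigma$, the limit $\mathcal M$ therefore has a density bounded by $1$ with respect to this measure. By (4.2) the density is invariant under $\Gamma\times\Gamma$. Ergodicity in $(x,s)$, and then in $(y,s)$, shows that it is constant.

Let $H\in C_c$ be real with zero integral for $\mu\otimes\mu\otimes\mathrm{Leb}$, and take $\sigma(T)=\operatorname{sign}\mathcal M_T(H)$. We conclude that $\int_0^R|\mathcal M_T(H)|\,dT=o(A(R))$. By (4.1) and approximation in $L^1(ds)$, this extends to
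$$H(x,y,s)=e^{\delta s}\Big(F(x,y)1_{s\le r}-e^{\delta r}1_{s\le0}\int F\,d(\mu\otimes\mu)\Big),$$
which is the assertion.

### Part (2)

Take $G\le1$ as in Lemma 3.1 and $0\le\chi\in C_c(\mathbb R)$. Insert the partition of unity into $\mathcal M_T(\chi)$, and write $g=\alpha w\beta^{-1}$ as in (2.4). Multiply each term with $w\in\mathcal A^k$ by $G(k/a(T))$, and call the result $\mathcal M_{T,G}(\chi)$. By (2.3), (TD) and the definition of $c_0$,
$$\frac T{a(T)}\mathcal M_{T,G}(\chi)\to c_0\,\gamma\,\mathbb E[YG(Y)]\int\chi.\tag{4.3}$$
Now $\mathcal M_{T,G}(\chi)\le\mathcal M_T(\chi)$. Let $G\uparrow1$ and $\chi(s)\uparrow\delta e^{\delta s}1_{s<0}$. By (3.1), $\liminf\delta e^{-\delta T}N(T)/u(T)\ge1$.

The integrals of $\delta e^{-\delta T}N(T)$ and of $u(T)$ over $[1,R]$ are both asymptotic to $A(R)$. We conclude as at the end of the proof of Theorem A.

### Part (3)

We bound the terms discarded by $G$. The estimate is a local large deviation bound of the kind in [CD], and the threshold $\frac12$ is that of [GL, MT].

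Let $T_n$ satisfy $a(T_n)\sim n$, so that $T_n$ is regularly varying with index $1/\gamma$. Let $n$ and $T$ be large. Suppose that $w$ has between $3n$ and $4n$ letters and that $|w|\in[T,T+1]$. By (2.1), either its first $2n$ letters or its last $2n$ letters form a word $v$ with $T/3\le|v|\le2T$. The remaining word $w'$ has between $n$ and $2n$ letters, and $|w'|=T-|v|+O(1)$.

Apply (3.2) at time $T_n$, and then (2.7). With $x=n/a(T)$,
$$\sum_{3n\le k\le4n}m_k[T,T+1]\le C\frac n{T_n}\,m_{2n}[T/3,2T]\le C\frac n{T_n}\min(x,e^{-x/C}).$$
Since $2-1/\gamma>0$, Potter's bounds show that this is at most $C\frac{a(T)}T\min(x^\varepsilon,x^{-1})$ for some $\varepsilon>0$.

Sum over $n=\lfloor(5/4)^i\rfloor$. The intervals $[3n,4n]$ cover all large $k$. By (2.7), each fixed $k$ contributes $O(1/a(T))=o(a(T)/T)$. Hence
$$\lim_{D\to\infty}\ \limsup_{T\to\infty}\ \frac T{a(T)}\sum_{k/a(T)\notin[1/D,D]}m_k[T,T+1]=0.$$
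Together with (4.3), this gives $\mathcal M_T(\chi)/u(T)\to\int\chi$ for all $\chi\in C_c(\mathbb R)$.

In particular $A(T+1)-A(T)=O(u(T))$. As $u$ is regularly varying, the convergence extends to $\chi(s)=\delta e^{\delta s}1_{s\le0}$. ∎

## §5 Proof of Theorem D

The construction is a two-sided version of the *nice sets* of one-dimensional dynamics; see Przytycki and Rivera-Letelier [PR].

The pairs in $\Lambda^2$ whose geodesic projects to one meeting the interior of $K$ form a non-empty open set. The set $\Lambda$ is perfect, and only countably many of its points are fixed by non-trivial elements. So we can choose such a pair $(\xi^+,\xi^-)$ with $\xi^+$ fixed by no $g\ne e$.

Let $B_j^\pm$ be the open ball in $\Lambda$ with centre $\xi^\pm$ and radius $jr$. Using discreteness, take $r\le\kappa/24$ so small that

- every geodesic from $B_3^-$ to $B_3^+$ projects to one meeting $K$, and
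- every $g\neq e$ with $gB_3^+\cap B_3^+\ne\emptyset$ satisfies $e^{-|g|}\le\kappa^3/128$.

**Lemma 5.1.** *If $g\ne e$ maps some $(x^+,x^-)\in B_3^+\times B_3^-$ into $B_3^+\times B_3^-$, then $g$ or $g^{-1}$ is forward.*

**Proof.** By (0.1),
$$\rho(g^{-1}o,x^+)\,\rho(g^{-1}o,x^-)\le2e^{-|g|}/\kappa\le(\kappa/8)^2.$$
Suppose that $\rho(g^{-1}o,x^-)\le\kappa/8$. Then $g^{-1}o\in\Omega^-$ and $\rho(g^{-1}o,x^+)\ge\kappa/2$. By (0.1) again, $\rho(go,gx^+)\le2e^{-|g|}/\kappa\le\kappa/8$. So $go\in\Omega^+$, and $g$ is forward. If instead the other factor is at most $\kappa/8$, the same argument shows that $g^{-1}$ is forward. ∎

It follows that a non-trivial $g$ is forward whenever $gW^+\subset W^+$ and $g^{-1}W^-\subset W^-$ for some non-empty open sets $W^\pm\subset B_3^\pm$. Otherwise $g^{-1}$ would be forward, and would shrink the positive diameter of $W^+$, although $W^+\subset g^{-1}W^+$.

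This applies to the non-trivial elements of the monoid
$$\Sigma_3=\{g:\ gB_3^+\subset B_3^+,\ g^{-1}B_3^-\subset B_3^-\}.$$
Put $\tau(g)=b(g^{-1},\xi^-)$. By (0.2), $e$ is the unique minimizer of $\tau$ on $\Sigma_3$. Make $\Sigma_3$ a graph by joining $g$ and $g'$ when $gB_1^+$ meets $g'B_1^+$.

**Lemma 5.2.** *If $Q\subset\Sigma_3$ is finite and connected, and $g_0$ minimizes $\tau$ on $Q$, then $QB_1^+\subset g_0B_2^+$.*

**Proof.** We use induction on $\#Q$. Let $Q'$ be a component of $Q\setminus\{g_0\}$, and let $g_1$ minimize $\tau$ on $Q'$. By induction $Q'B_1^+\subset g_1B_2^+$, and by connectedness this set meets $g_0B_1^+$.

Put $g=g_0^{-1}g_1$. Then $gB_2^+$ meets $B_1^+$. Also $g$ maps $g_1^{-1}\xi^-\in B_3^-$ to $g_0^{-1}\xi^-\in B_3^-$. So Lemma 5.1 applies. If $g^{-1}$ were forward, we would have
$$\tau(g_0)=b(g,g_1^{-1}\xi^-)+\tau(g_1)>\tau(g_1),$$
contrary to the choice of $g_0$. Hence $g$ is forward, and $gB_2^+$ has diameter less than $r$. Therefore $gB_2^+\subset B_2^+$, which gives $Q'B_1^+\subset g_0B_2^+$. ∎

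Let $\mathcal C$ be the component of $e$ in $\Sigma_3$, and let $U=\mathcal CB_1^+$. This set is open, and $B_1^+\subset U\subset B_2^+$ by Lemma 5.2.

Suppose that $g\in\Sigma_3$ and that $gU$ meets $U$. Then $g\mathcal C$ is a connected subset of $\Sigma_3$ which meets, or is adjacent to, $\mathcal C$. So $g\mathcal C\subset\mathcal C$, and $gU\subset U$.

The same construction, with $\Sigma_3^{-1}$ and the signs exchanged, gives an open set $V$ with $B_1^-\subset V\subset B_2^-$. It satisfies $g^{-1}V\subset V$ whenever $g\in\Sigma_3$ and $g^{-1}V$ meets $V$.

Property (M1) follows from the observation after Lemma 5.1. For (M2), suppose that $g\ne e$ and that $g(U\times V)$ meets $U\times V$. By Lemma 5.1 we may assume that $g$ is forward, replacing it by $g^{-1}$ if necessary. Then $gB_3^+$ has diameter at most $r$ and meets $B_2^+$, so it lies in $B_3^+$. Likewise $g^{-1}B_3^-\subset B_3^-$. Thus $g\in\Sigma_3$, and the two preceding paragraphs give $g\in\Sigma$. ∎

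## References

[AS] J. Aaronson, T. Sera, *Tied-down occupation times of infinite ergodic transformations*, arXiv preprint, 2019.

[Ba] M. Babillot, *On the mixing property for hyperbolic systems*, Israel J. Math. 129 (2002).

[BGT] N. H. Bingham, C. M. Goldie, J. L. Teugels, *Regular Variation*, Cambridge University Press, 1987.

[Br] L. Breiman, *Probability*, Addison-Wesley, 1968.

[CD] F. Caravenna, R. Doney, *Local large deviations and the strong renewal theorem*, Electron. J. Probab. 24 (2019).

[CLT] D. Constantine, J.-F. Lafont, D. J. Thompson, *Strong symbolic dynamics for geodesic flow on CAT(−1) spaces and other metric Anosov flows*, arXiv:1808.04395.

[GL] A. Garsia, J. Lamperti, *A discrete renewal theorem with infinite mean*, Comment. Math. Helv. 37 (1962/63).

[GOT] P. Greenwood, E. Omey, J. L. Teugels, *Harmonic renewal measures*, Z. Wahrsch. Verw. Gebiete 59 (1982).

[He] H. Hennion, *Sur un théorème spectral et son application aux noyaux lipchitziens*, Proc. Amer. Math. Soc. 118 (1993).

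[La] S. P. Lalley, *Renewal theorems in symbolic dynamics, with applications to geodesic flows, noneuclidean tessellations and their fractal limits*, Acta Math. 163 (1989).

[Li] C. Liverani, *Decay of correlations*, Ann. of Math. 142 (1995).

[LP] J. Li, W. Pan, *Exponential mixing of geodesic flows for geometrically finite hyperbolic manifolds with cusps*, Invent. Math. 231 (2023).

[Ma] G. A. Margulis, *Certain applications of ergodic theory to the investigation of manifolds of negative curvature*, Funct. Anal. Appl. 3 (1969).

[MT] I. Melbourne, D. Terhesiu, *Operator renewal theory and mixing rates for dynamical systems with infinite measure*, Invent. Math. 189 (2012).

[NS] B. Nica, J. Špakula, *Strong hyperbolicity*, Groups Geom. Dyn. 10 (2016).

[PR] F. Przytycki, J. Rivera-Letelier, *Statistical properties of topological Collet–Eckmann maps*, Ann. Sci. École Norm. Sup. 40 (2007).

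[PS] M. Pollicott, R. Sharp, *Orbit counting for some discrete groups acting on simply connected manifolds with negative curvature*, Invent. Math. 117 (1994).

[PTV] M. Peigné, S. Tapie, P. Vidotto, *Counting for some convergent groups*, arXiv:1707.08264.

[Ro] T. Roblin, *Ergodicité et équidistribution en courbure négative*, Mém. Soc. Math. Fr. 95 (2003).

[ST] B. Schapira, S. Tapie, *Narrow equidistribution and counting of closed geodesics on noncompact manifolds*, arXiv:1907.10898.

[Vi] P. Vidotto, *Ergodic properties of some negatively curved manifolds with infinite measure*, arXiv:1707.06056.
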